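\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\Ran}{\R_{\mathrm{an}}}
\newcommand{\Rexp}{\R_{\exp}}
\newcommand{\Ranexp}{\R_{\mathrm{an},\exp}}
\newcommand{\RRE}{\R^{\mathrm{RE}}_{\exp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Var}{Var}

\title[Volumes and integrability loci]{Volumes and integrability loci in o-minimal structures with the exponential}
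\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a parametric integral of a non-negative function definable in $\Ranexp$ converges on a definable set of parameters, and that it is definable there up to an arbitrarily small relative error. The same holds in $\Rexp$ and in the Pfaffian closure of $\Ran$. Definability of the convergence locus was known for one variable of integration and for polynomially bounded structures.

In $\RRE$ we reach relative error $\eps$ with a function of bounded format, whose degree is polynomial in $\log(1/\eps)$ and in the degree of the integrand. This rests on the complex logarithmic--exponential preparation of Binyamini--Carmon--Novikov. As an application, we extend the stationary set estimate of Basu--Guo--Zhang--Zorin-Kranich to phases and amplitudes definable with the exponential.
\end{abstract}

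\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

\subsection{Background and main results}

\subsubsection{Parametric integrals}

Let $f:\R^m\times\R^n\to[0,\infty)$ be definable in an o-minimal structure, and put
\[
I_f(x)=\int_{\R^n}f(x,y)\,dy,\qquad \Fin(f)=\{x\in\R^m: I_f(x)<\infty\}.
\]
When $f$ is an indicator function, $I_f$ is the volume of the members of a definable family. Integration is not a first-order operation, and it is a long-standing problem to determine how much tameness survives it.

The globally subanalytic case is well understood. By Lion--Rolin and Comte--Lion--Rolin \cite{LR,CLR}, the set $\Fin(f)$ is then subanalytic, and $I_f$ is a polynomial in subanalytic functions and their logarithms. Cluckers--Miller \cite{CM1,CM2} showed that such polynomials form a class stable under integration and described their integrability loci. Cluckers--Comte--Rolin--Servi \cite{CCRS} added power functions and Mellin transforms. Outside of these explicit classes, Kaiser proved that $\Fin(f)$ is definable if $n=1$ \cite{K05}, and for all $n$ if the structure is polynomially bounded \cite{K12}.

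To our knowledge, definability of $\Fin(f)$ for $n\ge2$ has remained open in the presence of the exponential, already in $\Rexp$. The result for $n=1$ cannot be iterated, because convergence of the outer integral depends on the size of the inner one. The inner integral need not be definable: the Gamma function is not definable in $\Ranexp$ \cite{DMM}. We show that its size is nevertheless definable.

\begin{introthm}\label{thm:A}
Let $\cR$ be $\Rexp$, $\Ranexp$, or the Pfaffian closure of $\Ran$, and let $f\ge0$ be definable in $\cR$. Then $\Fin(f)$ is definable in $\cR$. For every $\eps>0$ there is a function $g$, definable in $\cR$, such that
\[
|g(x)-I_f(x)|\le\eps\, I_f(x)\qquad\text{for all }x\in\Fin(f).
\]
\end{introthm}

Definable approximations with small \emph{additive} error, for subsets of the unit cube, go back to Koiran and Karpinski--Macintyre \cite{Koi,KM}. These do not see the rate at which a volume tends to zero, or whether an unbounded set has finite volume. Our results imply, for instance, that the volume in a one-parameter family is asymptotic to a definable function (Corollary~\ref{cor:asymptotic}).

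\subsubsection{Sharp bounds}

In a sharply o-minimal structure \cite{BNZ1}, each definable set has a format and a degree, and the usual finiteness statements hold with bounds polynomial in the degree. Binyamini--Carmon--Novikov \cite{BCN} recently constructed such a filtration on $\RRE$, the expansion of the real field by $\exp$ and $\sin|_{[0,1]}$. With respect to it, the approximations of Theorem~\ref{thm:A} converge very quickly.

\begin{introthm}\label{thm:B}
Let $f\ge0$ be definable in $\RRE$, of format $F$ and degree $D$, and let $0<\eps\le1/2$. Then $\Fin(f)$ has format $O_F(1)$ and degree $\poly_F(D)$. There is a function $g$ of format $O_F(1)$ and degree $\poly_F(D,\log(1/\eps))$ with $|g-I_f|\le\eps I_f$ on $\Fin(f)$.
\end{introthm}

We do not decide whether the exact integrals $I_f$ generate an o-minimal structure. Theorem~\ref{thm:B} does limit how much they can oscillate (Corollary~\ref{cor:signs}).

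\subsubsection{Oscillatory integrals}

Basu--Guo--Zhang--Zorin-Kranich \cite{BGZZ} bound an oscillatory integral with semialgebraic phase by the measure of the largest set on which the phase is nearly constant. Their proof uses the o-minimality of subanalytic volumes, which has no known counterpart for $\Ranexp$. Our results provide a substitute.

\begin{introthm}\label{thm:C}
Let $a,\phi:\R^m\times\R^n\to\R$ be definable in $\Ranexp$. There is a constant $c$ such that, whenever $a(x,\cdot)$ is integrable,
\begin{equation}\label{eq:stationary}
\Big|\int_{\R^n}a(x,y)e^{i\phi(x,y)}\,dy\Big|\le c\,\sup_{s\in\R}\int_{\{y:\ s\le\phi(x,y)\le s+1\}}|a(x,y)|\,dy .
\end{equation}
\end{introthm}

\subsubsection{Auxiliary variables and complex cells}

The idea that we take from \cite{BCN} has two parts. The first, with roots in the geometric treatment of $\Ranexp$ in \cite{DS02}, is to regard the logarithms and exponentials in a definable function as additional variables. The function then factors through a polynomially bounded structure. The second is that, on a complex cell, the additional variables can be placed in annuli so thin that a bounded function hardly depends on them.

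We use the first part to construct primitives up to a bounded factor. The classical candidates for such a primitive are
\begin{equation}\label{eq:iteration}
G_0=f,\qquad G_{i+1}=fG_i/G_i'.
\end{equation}
All of them factor through one auxiliary space, say of dimension $N$. Hence $G_0,\dots,G_N$ satisfy a multiplicative relation up to a unit, and this forces the iteration to succeed after a number of steps that does not depend on the parameters. For a single germ, this is essentially Rosenlicht's asymptotic integration in Hardy fields of finite rank \cite{Ros}. The relation is a form of Wilkie's valuation inequality \cite{Wil}, and rank bounds of this kind were applied to germs in Pfaffian closures by Lion--Miller--Speissegger \cite{LMS}. What we need in addition is uniformity over all parameters and over the entire domain.

The primitives transform any convergent integral into the integral of a bounded function over the unit cube. The second part of the idea applies there. After the annular coordinates are discarded, only one coordinate depends on the variable of integration, and the integrand is a polynomial in it. We integrate this polynomial exactly.

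\subsection{Full statements}

Let $\cS$ be a polynomially bounded o-minimal expansion of the real field. Let $\cR$ be an o-minimal expansion of $\cS$ which defines $\exp$.

\begin{definition}\label{def:leaves}
Let $M\subset\R^N$ be a $C^2$ submanifold and $\cD$ a $C^1$ distribution on $M$, both definable in $\cS$. A \emph{leaf} is an embedded $C^1$ submanifold $L\subset M$, definable in $\cR$, with $T_pL=\cD(p)$ for all $p\in L$.

We say that $\cR$ is \emph{generated by leaves} over $\cS$ if every set definable in $\cR$ is a finite union of coordinate projections of sets $A\cap L$, with $A$ definable in $\cS$ and $L$ a leaf.
\end{definition}

From now on we assume this condition, and ``definable'' refers to $\cR$. The structures in Theorem~\ref{thm:A} satisfy it (Proposition~\ref{prop:examples}). We do not treat arbitrary o-minimal structures.

By \emph{the sharp case} we mean the setting of \cite{BCN}. There $\cS$ is sharply o-minimal with sharp cell decomposition, is analytically generated in the sense of \cite{Car}, and defines $\exp|_{[0,1]}$. Such an $\cS$ is a reduct of $\Ran$. The structure $\cR=\cS(\exp)$ carries the filtration of \cite[Section 2.3]{BCN}, which is sharply o-minimal with sharp cell decomposition. The main example is $\cR=\RRE$.

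\begin{theorem}\label{thm:cube}
Let $f:\R^m\times\R^n\to[0,\infty)$ be definable. Then $X=\Fin(f)$ is definable. Moreover, there are a constant $\Lambda\ge1$ and definable maps
\[
V:X\to[0,\infty),\quad \Psi:X\times(0,1)^n\to\R^n,\quad J:X\times(0,1)^n\to[0,1]
\]
such that $I_f\le V\le\Lambda I_f$ on $X$, and
\begin{equation}\label{eq:cube}
\int_{\R^n}h(y)f(x,y)\,dy=V(x)\int_{(0,1)^n}h(\Psi(x,u))\,J(x,u)\,du
\end{equation}
for all $x\in X$ and all bounded Borel functions $h$.

In the sharp case, if $f$ has format $F$ and degree $D$, then $\Lambda=\poly_F(D)$, and $X,V,\Psi,J$ have format $O_F(1)$ and degree $\poly_F(D)$.
\end{theorem}

\begin{theorem}\label{thm:approx}
Let $f$ be as above and let $0<\eps\le1/2$. There is a definable function $g$ with $|g-I_f|\le\eps I_f$ on $\Fin(f)$. In the sharp case, $g$ can be chosen of format $O_F(1)$ and degree $\poly_F(D,\log(1/\eps))$.
\end{theorem}

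These two theorems contain Theorems~\ref{thm:A} and~\ref{thm:B}. The general form of Theorem~\ref{thm:C} is Theorem~\ref{thm:stationary}.

\subsection{Structure of the paper}

Section~\ref{sec:cube} states a theorem on approximate primitives and deduces from it Theorem~\ref{thm:cube} and the first assertion of Theorem~\ref{thm:approx}. Section~\ref{sec:primitives} constructs the primitives. Complex cells appear only in Section~\ref{sec:complex}, which proves the sharp assertion of Theorem~\ref{thm:approx}. Section~\ref{sec:applications} contains the applications.

\subsection{Notation}

We write $O_F(1)$ for a quantity bounded in terms of $F$, and $\poly_F(D)$ for one bounded by a polynomial in $D$ that depends only on $F$.

To treat both cases at once, we use the following convention. In the sharp case, with input of format $F$ and degree $D$, a set or map is \emph{controlled} if it has format $O_F(1)$ and degree $\poly_F(D)$, and a number is controlled if it is $\poly_F(D)$. Outside the sharp case, the word means only ``definable'' or ``finite''. Control is preserved by first-order formulas of length $O_F(1)$, by definable choice, and by unions, intersections and cell decompositions of a controlled number of sets; see \cite[Section 2]{BNZ2}. The cells can be taken of class $C^k$ for $k=O_F(1)$. The axioms do \emph{not} say that the sum of a controlled number of controlled functions is controlled.

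A cell $C\subset\R^m\times\R$ is either a graph or a \emph{band} over its base, and $C_x$ is its fiber over $x$. A prime denotes the derivative in the last variable $y$. The \emph{oscillation} of a function is its supremum minus its infimum. Distances are taken in the maximum norm.

\section{Reduction to the unit cube}\label{sec:cube}

\subsection{Previous work}

We first explain why known theorems of the complement give Definition~\ref{def:leaves}.

\begin{proposition}\label{prop:examples}
Let $\cS$ be a polynomially bounded o-minimal structure.
\begin{enumerate}
\item If $\cS$ defines $\exp|_{[0,1]}$, then $\cS(\exp)$ is generated by leaves over $\cS$. In the sharp case, a controlled set requires a controlled number of sets $A\cap L$, where $N=O_F(1)$, the set $A$ is controlled in $\cS$, and $L$ is a product of lines and copies of the graph of $\exp$.
\item If $\cS$ has analytic cell decomposition, then its Pfaffian closure is generated by leaves over $\cS$.
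\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \cite{DS00,DS02}, the structure $\cS(\exp)$ is o-minimal, and its definable sets are finite unions of sets $\{\chi=1\}$, where $\chi$ is a composition of $\exp$, $\log$ and functions in $\cS$. Here $\log$ is extended by zero. In the sharp case, the number of these sets is controlled and each $\chi$ is composed of $O_F(1)$ controlled functions \cite[Sections 2.2--2.3]{BCN}.

Introduce a variable for each intermediate value of $\chi$. Each occurrence of $\exp$, and each logarithm of a positive number, can be expressed by an equation $a=e^b$ in a fresh pair of variables. All other conditions are definable in $\cS$. The equations $a=e^b$ define a leaf of the distribution given by $da=a\,db$.

(2) The Pfaffian closure is o-minimal and defines $\exp$ \cite{Sp}. Lion--Speissegger \cite{LS} prove that, under the stated hypothesis, each of its definable sets is nested sub-Pfaffian. This means that it is a projection of a finite union of finite intersections of sets in $\cS$ and nested Rolle leaves over $\cS$. The latter are leaves in our sense. A product of leaves is a leaf, and an intersection of leaves is a projection of the intersection of their product with a diagonal.
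\end{proof}

\subsection{From primitives to multiple integrals}

The following theorem is proved in Section~\ref{sec:primitives}.

\begin{theorem}[Approximate primitives]\label{thm:primitive}
Let $f:\R^m\times\R\to[0,\infty)$ be definable. There is a decomposition of $\R^{m+1}$ into a controlled number of controlled cells with the following property. On each band, either $f=0$, or $f>0$ and there is a controlled function $H$, of class $C^1$ in $y$, with
\[
f/3\le H'\le 3f .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Suppose that $n=1$. We work over one base cell of the decomposition given by Theorem~\ref{thm:primitive}. Let $C_1,\dots,C_K$ be the bands over it on which $f>0$, with functions $H_1,\dots,H_K$. If $K=0$, take $V$, $\Psi$ and $J$ to be zero. Otherwise, let $\ell_j(x)\in(0,\infty]$ be the oscillation of $H_j(x,\cdot)$. Then
\[
\ell_j(x)/3\le\int_{(C_j)_x}f(x,y)\,dy\le3\ell_j(x).
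\]
Thus $x\in X$ if and only if all $\ell_j(x)$ are finite, which is a controlled condition.

For such $x$, set $V=3K\max_j\ell_j$, so that $I_f\le V\le9KI_f$. The maximum is controlled, since its graph is $\bigcup_j\{v=\ell_j\}\cap\bigcap_j\{v\ge\ell_j\}$. For $(j-1)/K<u<j/K$, define $\Psi(x,u)\in(C_j)_x$ by
\[
H_j(x,\Psi(x,u))=\inf H_j(x,\cdot)+(Ku-j+1)\,\ell_j(x),
\]
and put
\[
J(x,u)=\frac{K\ell_j(x)}{V(x)}\cdot\frac{f}{H_j'}\big(x,\Psi(x,u)\big)\in[0,1].
\]
At the remaining values of $u$, put $\Psi=J=0$. Then $VJ=f(x,\Psi)\,\partial_u\Psi$ on each of the $K$ intervals, and \eqref{eq:cube} is the change of variables formula.

For $n>1$ we compose these maps triangularly, as in Knothe's rearrangement \cite{Kn}. Write $y=(\bar y,y_n)$. The case of one variable, with parameters $(x,\bar y)$, gives $X_1,V_1,\Psi_1,J_1,\Lambda_1$. Extend $V_1,\Psi_1,J_1$ by zero outside $X_1$. By induction, the function $V_1$, integrated over $\bar y$, gives $X_2,V_2,\Psi_2,J_2,\Lambda_2$.

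Let $B$ be the set of $x$ for which $\{\bar y:(x,\bar y)\notin X_1\}$ has empty interior. If $x\notin B$, then $I_f(x)=\infty$. If $x\in B$, this definable set has measure zero, so Tonelli's theorem gives
\[
I_f(x)\le\int V_1(x,\bar y)\,d\bar y\le\Lambda_1I_f(x).
\]
Hence $X=B\cap X_2$. On $X$ we take $V=V_2$, $\Lambda=\Lambda_1\Lambda_2$, and
\begin{align*}
\Psi(x,u)&=\big(\Psi_2(x,\bar u),\ \Psi_1(x,\Psi_2(x,\bar u),u_n)\big),\\
J(x,u)&=J_2(x,\bar u)\cdot J_1(x,\Psi_2(x,\bar u),u_n).
\end{align*}
Applying \eqref{eq:cube} in $y_n$ and then in $\bar y$ gives \eqref{eq:cube} for $f$. In the sharp case the induction has $n\le F$ steps, so all the data are controlled.
\end{proof}

\subsection{Riemann sums}\label{sec:riemann}

By \eqref{eq:cube} with $h=1$, for any function $g_1$ on $X$ we have
\begin{equation}\label{eq:relative}
\Big|g_1(x)-\int_{(0,1)^n}J(x,u)\,du\Big|\le\frac{\eps}{\Lambda}
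\quad\Longrightarrow\quad |V(x)g_1(x)-I_f(x)|\le\eps I_f(x).
\end{equation}
By o-minimality, the total variation of $J$ in each $u_i$ is bounded by a constant $b$, independently of $x$ and of the other $u_j$. The midpoint Riemann sum of mesh $1/q$ therefore differs from the integral by at most $nb/q$. This sum is a definable function of $x$. Taking $q$ large proves the first assertion of Theorem~\ref{thm:approx}.

\section{Approximate primitives}\label{sec:primitives}

We now prove Theorem~\ref{thm:primitive}, after two lemmas.

\subsection{Factoring the derivatives through one space}

The point of the next lemma is that $N$ does not depend on $k$.

\begin{lemma}\label{lem:jets}
Let $f:\R^m\times\R\to\R$ be definable. There is an integer $N\ge1$ with the following property. For every $k\ge1$, outside a definable set with finite fibers over $\R^m$, the space $\R^{m+1}$ is covered by finitely many definable sets $U$ on which
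\[
\partial_y^if=g_i\circ\Phi\qquad(0\le i\le k).
\]
Here $\Phi:U\to\R^N$ is definable, and $g_0,\dots,g_k:\R^N\to\R$ are definable in $\cS$. In the sharp case $N=O_F(1)$, and for $k=O_F(1)$ all these data are controlled.
\end{lemma}

\begin{proof}
Write the graph of $f$ as a finite union of projections of sets $A\cap L$. Adding zero coordinates, we may assume that these lie in one space $\R^N$, with coordinates $p=(x,y,v,w)$, and that $v=f(x,y)$ on each of them. Fix one of the sets, and let $M$ and $\cD$ be as in Definition~\ref{def:leaves}. We may assume that $A\subset M$.

Suppose that $A$ is a $C^{k+1}$ manifold. Call $\xi\in\cD(p)\cap T_pA$ a \emph{lift} if $dx(\xi)=0$ and $dy(\xi)=1$. The set of points admitting a lift is definable in $\cS$. A lift chosen by definable choice in $\cS$ is of class $C^k$ outside a set of dimension less than $\dim A$. By cell decomposition and induction on dimension, we may thus reduce to the case where $A$ is a $C^{k+1}$ manifold and one of the following holds:
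\begin{enumerate}
\item no point of $A$ admits a lift;
\item $A$ carries a $C^k$ vector field $\xi$ of lifts, definable in $\cS$.
\end{enumerate}
Let $U$ be the projection of $A\cap L$ to $\R^{m+1}$, and let $\Phi:U\to A\cap L$ be a definable section.

In case (1) the fibers of $U$ are finite. Otherwise some $\Phi(x,\cdot)$ would be differentiable on an interval, and its derivative would be a lift.

In case (2), let $p=\Phi(x,y)$ and let $\gamma$ be the integral curve of $\xi$ in $A$ through $p$. Near $p$, extend $\xi$ to a $C^1$ vector field on $M$ and project it orthogonally onto $\cD$. The resulting $C^1$ field agrees with $\xi$ on $A$ and is tangent to $L$. It has an integral curve through $p$ inside $L$, and by uniqueness this curve is $\gamma$. Thus $\gamma(s)\in A\cap L$ for small $s$, and so
\[
v(\gamma(s))=f(x,y+s).
\]
It follows that $\partial_y^if(x,y)=(\xi^iv)(p)$. We take $g_i=\xi^iv$, extended by zero outside $A$. In the sharp case, control follows from Proposition~\ref{prop:examples}, since the construction has $O_F(1)$ stages.
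\end{proof}

\subsection{A multiplicative relation}

We use the preparation theorem of van den Dries--Speissegger \cite{DS02}. For the sharp form, see \cite[Theorem 5.3]{Car} and \cite[Section 3]{BCN}.

\begin{theorem}\label{thm:prep}
Let $h_0,\dots,h_k:\R^{N-1}\times\R\to\R$ be definable in $\cS$. Then $\R^N$ is covered by finitely many sets on each of which
\[
h_i(\bar p,p_N)=|p_N-\theta(\bar p)|^{\lambda_i}\,a_i(\bar p)\,u_i(\bar p,p_N),\qquad p_N\ne\theta(\bar p),
\]
where $\lambda_i\in\R$, $u_i>0$, and $\log u_i$ has oscillation at most $1$. The sets and the functions $\theta,a_i,u_i$ are definable in $\cS$. In the sharp case, with $k=O_F(1)$, they and their number are controlled, and the $\lambda_i$ are rational numbers of controlled height.
\end{theorem}

\begin{lemma}\label{lem:relation}
Let $h_0,\dots,h_N:\R^N\to\R$ be definable in $\cS$. There are a controlled number $\Omega\ge1$ and a cover of $\{h_0\cdots h_N\ne0\}$ by a controlled number of controlled sets with the following property. For each of the sets there is $\alpha\in\R^{N+1}\setminus\{0\}$, whose first non-zero entry is $1$, such that $\sum_i|\alpha_i|\le\Omega$ and the oscillation of $\sum_i\alpha_i\log|h_i|$ on the set is at most $\Omega$.
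\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:prep} to the $h_i$, then to the coefficients $a_i$, and so on through all $N$ variables. On each resulting set,
\[
\log|h_i|=\sum_{j=1}^N\lambda_{ij}\log|p_j-\theta_j|+e_i,
\]
where $e_i$ has oscillation at most $N$. The $N+1$ vectors $(\lambda_{ij})_j\in\R^N$ satisfy a non-trivial linear relation $\alpha$, which we normalize as required. The oscillation of $\sum\alpha_i\log|h_i|=\sum\alpha_ie_i$ is at most $N\sum|\alpha_i|$. In the sharp case, Cramer's rule gives a rational $\alpha$ of controlled height.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:primitive}}

Let $N$ be given by Lemma~\ref{lem:jets}. To keep track of the denominators in \eqref{eq:iteration}, define
\[
P_0=f,\quad Q_0=1,\qquad P_{i+1}=fP_iQ_i,\quad Q_{i+1}=P_i'Q_i-P_iQ_i'.
\]
Then $P_i$ and $Q_i$ are universal polynomials in $f,\dots,\partial_y^if$. Put $G_i=P_i/Q_i$ where $Q_i\ne0$, and $G_i=0$ elsewhere.

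By Lemma~\ref{lem:jets} with $k=N$, the functions $G_0,\dots,G_N$ are piecewise of the form $h_i\circ\Phi$, with $h_i$ definable in $\cS$. Apply Lemma~\ref{lem:relation} on each piece, with a common value of $\Omega$, and pull the resulting sets back by $\Phi$. Take a cell decomposition compatible with these sets. We may assume that on every band $f$ is of class $C^{N+2}$ in $y$, and that $f,Q_1,\dots,Q_{N+1}$ have constant sign.

Fix a band $C$ on which $f>0$. We will subdivide it into a controlled number of controlled sets, and a common cell decomposition of all the subdivisions will prove the theorem.

Let $r\le N+1$ be maximal such that $Q_0,\dots,Q_r$ do not vanish on $C$. Then $G_0,\dots,G_r$ have constant non-zero sign, and $G_{i+1}=fG_i/G_i'$ for $i<r$. Set $t_{-1}=y$ and $t_i=\log|G_i|$ for $0\le i\le r$. We obtain
\begin{equation}\label{eq:fGt}
f=G_i\,t_{i-1}'\qquad(0\le i\le r).
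\end{equation}

\subsubsection{The case of bounded oscillation}\label{sec:bounded}

Suppose that, for some $0\le j\le r$, the oscillation of $t_j$ on every fiber of $C$ is at most $4\Omega$. Choose a controlled section $y_0(x)$ of $C$. Subdivide $C$ according to the integer
\[
\kappa=\lfloor t_j(x,y)-t_j(x,y_0(x))\rfloor,
\]
which takes a controlled number of values. On the part corresponding to $\kappa$, put
\[
H(x,y)=e^\kappa\,G_j(x,y_0(x))\,t_{j-1}(x,y).
\]
By \eqref{eq:fGt}, the ratio $H'/f$ equals $e^\kappa G_j(x,y_0(x))/G_j(x,y)$. This lies in $(e^{-1},1]$, as required.

If $r\le N$, then $G_r'=Q_{r+1}/Q_r^2=0$, and this case applies with $j=r$.

\subsubsection{The remaining cases}

Assume now that $r=N+1$. For $1\le i\le N$, let
\[
\eta_i=G_{i+1}/G_i=t_{i-1}'/t_i'.
\]
Differentiating $G_{i+1}=\eta_iG_i$ and using \eqref{eq:fGt} twice, we find
\begin{equation}\label{eq:key}
G_{i+1}'=G_{i+1}t_i'+\eta_i'G_i=f\cdot\big(1+\eta_i'/t_{i-1}'\big).
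\end{equation}
Subdivide so that each inequality $|\eta_i'|\le\frac12|t_{i-1}'|$ and $|\eta_i|\le2\Omega$ holds either everywhere or nowhere on the band.

If $|\eta_i'|\le\frac12|t_{i-1}'|$ for some $i$, then \eqref{eq:key} shows that $H=G_{i+1}$ has the required property.

Otherwise $|t_{i-1}'|<2|\eta_i'|$ for all $i$. In particular, each $\eta_i$ is monotone on the fibers. If $|\eta_i|\le2\Omega$ for some $i$, then $\eta_i$, which has constant sign, has oscillation at most $2\Omega$. Hence $t_{i-1}$ has oscillation at most $4\Omega$ on each fiber, and Section~\ref{sec:bounded} applies.

Finally, suppose that $|\eta_i|>2\Omega$ for all $i$. Then $|t_i'|\le|t_j'|/(2\Omega)$ whenever $0\le j<i\le N$. Let $\alpha$ be the vector given by Lemma~\ref{lem:relation} on $C$, let $\alpha_j=1$ be its first non-zero entry, and put $T=\sum_i\alpha_it_i$. Then
\[
|T'-t_j'|\le\sum_{i>j}|\alpha_i|\,|t_i'|\le\tfrac12|t_j'|.
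\]
So $T$ is monotone on the fibers, and $|t_j'|\le2|T'|$. The oscillation of $T$ is at most $\Omega$. Therefore the oscillation of $t_j$ on each fiber is at most $2\Omega$, and Section~\ref{sec:bounded} applies once more. \qed

\section{Complex cells}\label{sec:complex}

This section concerns only the sharp case, and $0<\eps\le1/2$. We widen the meaning of ``controlled'' to allow polynomial dependence on $\log(1/\eps)$, and on the number $k$ of given functions when there are several. Formats must still be $O_F(1)$. We identify parameter spaces $\R^m$ with $(0,1)^m$ by a fixed semialgebraic bijection. To \emph{truncate} a function is to compose it with the nearest point map $\R\to[0,1]$.

\subsection{Discarding the annuli}

A complex cell $\cC\subset\mathbb C^\ell$ is built one coordinate at a time. Each fiber is a point, a disc, a punctured disc, a disc complement or an annulus, with radii given by holomorphic functions of the earlier coordinates. In the extension $\cC^{\boldsymbol\delta}$, the outer radius of the $j$-th fiber is divided by $\delta_j$ and the inner radius is multiplied by $\delta_j$.

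A holomorphic function $G$ on $\cC^{\boldsymbol\delta}$ with $|G|\le2$ has a Laurent expansion in normalized monomials,
\begin{equation}\label{eq:laurent}
G=\sum_{\beta\in\mathbb Z^\ell}c_\beta\,\mathbf z^{[\beta]},\qquad |c_\beta|\le2\prod_j\delta_j^{|\beta_j|},\qquad |\mathbf z^{[\beta]}|\le1\ \text{on }\cC;
\end{equation}
see \cite[Proposition 29]{BN} and \cite[Section 5.1]{BCN}. A disc coordinate $z_j$ of radius $r_j$ enters $\mathbf z^{[\beta]}$ through the factor $(z_j/r_j)^{\beta_j}$, with $\beta_j\ge0$.

We need the main preparation theorem of \cite[Section 4.2]{BCN}, in the normalized form of \cite[Section 5.1]{BCN}.

\begin{theorem}[Binyamini--Carmon--Novikov]\label{thm:BCN}
Let $Z\subset[0,1]^n$ have format $F$, degree $D$ and dimension less than $n$, and let $t\ge1$. Then $Z$ is a union of $\poly_F(D,t)$ cells. For each cell $C$ there are a real complex cell $\cC\subset\mathbb C^\ell$ with $\ell=O_F(1)$, a map $\sigma$ from $C$ to the positive real part of $\cC$, and holomorphic functions $G_1,\dots,G_n$ on $\cC^{\boldsymbol\delta}$, such that:
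\begin{enumerate}
\item $x_i=G_i\circ\sigma$ on $C$, and $|G_i|\le2$ on $\cC^{\boldsymbol\delta}$;
\item $\delta_j\le1/4$ for disc coordinates, and $\delta_j\le4^{-t}$ for all others;
\item the coordinates of $\sigma$ form $n$ consecutive blocks, where the $i$-th block depends only on $x_1,\dots,x_i$ and is empty if $C$ is of graph type in $x_i$;
\item only the first coordinate of a block can be a disc coordinate.
\end{enumerate}
The sets $C,\cC$ and the map $\sigma$ have format $O_F(1)$ and degree $\poly_F(D,t)$.
\end{theorem}

In the terminology of \cite{BCN}, the map $\sigma$ is a recursive log--exp scale followed by the inverse of a power map.

\begin{lemma}\label{lem:arcs}
Let $f:(0,1)^m\times(0,1)\to[0,1]$ have format $F$ and degree $D$. Its domain has a decomposition into a controlled number of controlled cells $C$, on each of which
\[
|y-Y(w(x),z(x,y))|\le\eps,\qquad |f(x,y)-P(w(x),z(x,y))|\le\eps .
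\]
Here $w$ and $z$ are controlled maps with values in $[0,1]^m$ and $[0,1]$, and on bands $z$ is monotone and $C^1$ in $y$. The real polynomials $Y,P$ have controlled degree and are $L$-Lipschitz on $[0,1]^{m+1}$, with $L=O_F(1)$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:BCN} to the graph of $f$, and expand the functions representing $y$ and $f$ as in \eqref{eq:laurent}. Let $\|\beta\|$ be the sum of the $|\beta_j|$, with weight $1$ on disc coordinates and weight $t$ on the others. Then $|c_\beta|\le2\cdot4^{-\|\beta\|}$. The terms with $\|\beta\|\ge t$ contribute at most
\[
2\cdot2^{-t}\sum_{\beta\in\mathbb Z^\ell}2^{-|\beta|}=2\cdot3^\ell\,2^{-t},
\]
which is at most $\eps$ for a suitable $t=O_F(1)\log(1/\eps)$.

The other terms form a polynomial of degree less than $t$ in the normalized disc coordinates $z_j/r_j$. On the positive real part, up to a constant sign, these coordinates lie in $[0,1]$. The last block of $\sigma$ is empty. The first $m$ blocks contain at most $m$ disc coordinates, and these, with their radii, depend only on $x$. They give $w$. The block of $y$ contains at most one disc coordinate, which gives $z$. Missing coordinates are set to zero.

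We take real parts of the coefficients. The Lipschitz bound follows from $\sum|\beta||c_\beta|=O_F(1)$. A further cell decomposition makes $z$ monotone and $C^1$ in $y$.
\end{proof}

\subsection{Long sums}

Lemma~\ref{lem:arcs} allows us to integrate over each cell. We must then add the contributions of many cells without increasing the format. To do so, we approximate all the summands by polynomials in the same few variables.

For semialgebraic maps this follows from the algebraic lemma of Binyamini--Novikov--Zak \cite[Section 5]{BNZ2}. It says the following. Let $s:(0,1)^m\to(0,1)^k$ have semialgebraic components of format $F$ and degree $D$, and let $r\ge1$. Then there are $\poly_F(D,r,k,\log(1/\eps))$ maps $\psi_\nu:(0,1)^m\to(0,1)^m$ such that each $s\circ\psi_\nu$ has all derivatives of order at most $r$ bounded by $1$, and every value of $s$ is within $\eps$ of a value of some $s\circ\psi_\nu$. For a suitable $r=O_m(1)\log(1/\eps)$, each $s\circ\psi_\nu$ is within $\eps$ of its Taylor polynomial of degree $r-1$. After rescaling the target, this proves the semialgebraic case of the next statement.

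\begin{proposition}\label{prop:cover}
Let the components of $g:(0,1)^m\to[0,1]^k$ have format $F$ and degree $D$. There is a controlled number of polynomial maps $R_\nu:(0,1)^m\to\R^k$, of controlled degree, such that every value of $g$ is within $\eps$ of a value of some $R_\nu$.
\end{proposition}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Write the variables as $(x,y)\in(0,1)^{m-1}\times(0,1)$. It suffices to achieve error $6\eps$.

We first make the usual $C^1$ reparametrization. Take a cell decomposition such that, on each band, the functions $y,g_1,\dots,g_k$ are $C^1$ in $y$ and one of them has the largest derivative in absolute value throughout. Use this function, affinely rescaled to $(0,1)$ on each fiber, as the new variable $y$. On a graph, regard $g$ as a function independent of the new variable. Treat each cell separately, extending by zero outside its base. We may thus assume that every $g_i(x,\cdot)$ is $1$-Lipschitz.

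Apply Lemma~\ref{lem:arcs} to each $g_i$. For a resulting cell $C$, denote its data by $w_C,z_C,Y_C,P_C$. Let $z_C^-(x)$ and $z_C^+(x)$ be the infimum and supremum of $z_C$ on $C_x$, and let $\chi_C$ be the indicator function of the base of $C$. Let $h(x)$ be the list of all $\chi_C,w_C,z_C^\pm$, extended by zero, for all $i$ and $C$. This is a controlled number of controlled functions of $m-1$ variables. Apply the inductive hypothesis to $h$, with error $\eps'=\eps/(L+3)$.

Fix one of the resulting polynomial maps $R(\xi)$, and denote its truncated components by $\hat\chi_C,\hat w_C,\hat z_C^\pm$. Let $\Gamma_i(\xi)\subset\R^2$ be the union of the arcs
\[
\big\{(Y_C,P_C)(\hat w_C(\xi),\zeta):\ \zeta\text{ lies between }\hat z_C^-(\xi)\text{ and }\hat z_C^+(\xi)\big\},
\]
endpoints included, over the cells $C$ of $g_i$ with $\hat\chi_C(\xi)>1/2$. Let $s_i(\xi,y)$ be the truncation of
\begin{equation}\label{eq:inf}
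\inf\{b+|y-a|:(a,b)\in\Gamma_i(\xi)\},
\end{equation}
with $s_i=1$ if $\Gamma_i(\xi)$ is empty. Each $s_i$ is a controlled semialgebraic function.

Given $x$, choose $R$ and $\xi$ with $|h(x)-R(\xi)|\le\eps'$. Then $\Gamma_i(\xi)$ is within Hausdorff distance $\eps+L\eps'\le2\eps$ of the graph of $g_i(x,\cdot)$. As this function is $1$-Lipschitz, the infimum \eqref{eq:inf} taken over its graph equals $g_i(x,y)$. Hence
\[
|g_i(x,y)-s_i(\xi,y)|\le4\eps\qquad\text{for all }i\text{ and }y.
\]
It remains to apply the semialgebraic case, with error $2\eps$, to the map $s=(s_1,\dots,s_k)$ attached to each $R$.
\end{proof}

\begin{corollary}\label{cor:sum}
With $g$ as above, there is a controlled function within $\eps$ of $g_1+\dots+g_k$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:cover} with error $\eps/k$. For each $\nu$, consider the set of triples $(x,\xi,v)$ satisfying
\[
v=\sum_iR_{\nu,i}(\xi),\qquad |g_i(x)-R_{\nu,i}(\xi)|\le\eps/k\quad(1\le i\le k).
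\]
The first condition is a single polynomial equation, so this is an intersection of $k+1$ controlled sets. Project away $\xi$ and take the union over $\nu$. The resulting set is controlled. Its fiber over $x$ is non-empty and lies within $\eps$ of $\sum_ig_i(x)$. The infimum of the fiber is the required function.
\end{proof}

\subsection{Integration over the cube}

\begin{proposition}\label{prop:additive}
Let $J:\R^m\times(0,1)^n\to[0,1]$ have format $F$ and degree $D$. There is a controlled function $g:\R^m\to[0,1]$ with
\[
\Big|g(x)-\int_{(0,1)^n}J(x,y)\,dy\Big|\le\eps\qquad\text{for all }x.
\]
\end{proposition}

\begin{proof}
We can integrate one variable at a time, with error $\eps/n$ at each step. So assume that $n=1$. Apply Lemma~\ref{lem:arcs} to $J$ with an error $\eps'$ to be chosen, and let $K$ be the number of bands.

Fix a band $C$ with fiber $C_x=(a,b)$. On this fiber put $\tilde y=Y(w,z)$ and $\tilde J=P(w,z)$. Then $|\tilde J|\le2$. Since $z$ is monotone, $\tilde J$ and $\tilde y$ have total variation at most $L$. Write
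\[
\int_a^bJ\,dy-\int_a^b\tilde J\,d\tilde y=\int_a^b(J-\tilde J)\,dy+\int_a^b\tilde J\,d(y-\tilde y).
\]
Integrating the last term by parts bounds the right-hand side by $(L+5)\eps'$. On the other hand, if $W(w,\zeta)$ is a polynomial with $\partial_\zeta W=P\,\partial_\zeta Y$, then
\[
\int_a^b\tilde J\,d\tilde y=W\big(w(x),z(x,b^-)\big)-W\big(w(x),z(x,a^+)\big).
\]
This is a controlled function of $x$. Let $g_C$ be its truncation, extended by zero outside the base of $C$.

The sum $\sum_Cg_C$ is within $K(L+5)\eps'$ of the integral of $J$. Since $K=\poly_F(D,\log(1/\eps'))$, this error is at most $\eps/2$ for $\eps'=(\eps/D)^c$ with a suitable $c=O_F(1)$. Apply Corollary~\ref{cor:sum} to the $g_C$ with error $\eps/2$, and truncate the result.
\end{proof}

To finish the proof of Theorem~\ref{thm:approx}, apply Proposition~\ref{prop:additive} with error $\eps/\Lambda$ to the function $J$ of Theorem~\ref{thm:cube}, extended by zero. Since $\Lambda=\poly_F(D)$, the sharp assertion follows from \eqref{eq:relative}. \qed

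\section{Asymptotics and oscillatory integrals}\label{sec:applications}

We return to a general structure $\cR$ generated by leaves, and to the original meaning of ``controlled''.

\subsection{Asymptotics and loci}

\begin{corollary}\label{cor:asymptotic}
Let $f:\R\times\R^n\to[0,\infty)$ be definable. As $x\to\infty$, either $I_f$ is eventually zero, or it is eventually infinite, or $I_f(x)/g(x)\to1$ for some definable $g>0$.
\end{corollary}

\begin{proof}
The sets $\Fin(f)$ and $\{I_f=0\}=\{V=0\}$ are definable, so we may assume that $0<I_f(x)<\infty$ for large $x$. By o-minimality, $J(x,u)$ has a limit as $x\to\infty$ for each $u$. By dominated convergence, $I_f/V$ tends to some $c\in[1/\Lambda,1]$. Take $g=cV$.
\end{proof}

\begin{corollary}
For definable $f:\R^m\times\R^n\to\R$, the set of pairs $(x,p)$ with $0<p<\infty$ and $f(x,\cdot)\in L^p(\R^n)$ is definable. For a definable family of sets $Z_x$ of dimension at most $d$, the Hausdorff measure $\mathcal H^d(Z_x)$ is finite on a definable set, on which it is definable up to any relative error $\eps>0$.
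\end{corollary}

\begin{proof}
The function $|f|^p$ is definable in $(x,p,y)$, so the first claim follows from Theorem~\ref{thm:cube}. For the second, a $C^1$ cell decomposition writes $Z_x$, up to a set of smaller dimension, as a finite disjoint union of graphs over open subsets of coordinate $d$-planes. Their area elements are definable. Apply Theorems~\ref{thm:cube} and~\ref{thm:approx} to each of them and add the results.
\end{proof}

\subsection{The stationary set estimate}

The proof in \cite{BGZZ} uses that a semialgebraic volume changes monotonicity a bounded number of times. We do not know this for $\cR$, but the following consequence of it still holds.

\begin{proposition}\label{prop:variation}
Let $f(x,s,y)\ge0$ be definable, with $s\in\R$. There is a controlled number $c$ such that, for every $x$ and every interval $T$ on which $I_f(x,\cdot)$ is finite,
\[
\Var_{s\in T}I_f(x,s)\le c\,\sup_{s\in T}I_f(x,s).
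\]
\end{proposition}

\begin{proof}
Let $\mu$ be the supremum. For fixed $(x,u)$, the function $s\mapsto V(x,s)J(x,s,u)$ takes values in $[0,\Lambda\mu]$ on $T$. It is monotone on each of $K$ points or intervals partitioning $T$, where $K$ is controlled and independent of $(x,u)$. Its variation is therefore at most $2K\Lambda\mu$. By \eqref{eq:cube}, $I_f(x,\cdot)$ is the average of these functions over $u$.
\end{proof}

\begin{theorem}\label{thm:stationary}
The estimate \eqref{eq:stationary} holds for $a$ and $\phi$ definable in $\cR$. In the sharp case, if they have format $F$ and degree $D$, it holds with $c=\poly_F(D)$.
\end{theorem}

\begin{proof}
We follow \cite{BGZZ}. Splitting $a$ into its positive and negative parts, assume that $a\ge0$. Fix $x$, and let $S(s)$ be the integral on the right of \eqref{eq:stationary}. Then $S$ is bounded and integrable, and Fubini's theorem gives
\[
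\int_\R S(s)e^{is}\,ds=\frac{1-e^{-i}}{i}\int_{\R^n}a\,e^{i\phi}\,dy .
\]
The left-hand side equals $\frac12\int_\R(S(s)-S(s+\pi))e^{is}\,ds$, so its absolute value is at most $\frac\pi2\Var S$. Now apply Proposition~\ref{prop:variation} to the definable function $a\cdot\mathbf 1_{\{s\le\phi\le s+1\}}$.
\end{proof}

\subsection{Sign changes}

Our last statement shows that a signed integral can change sign many times only if almost all of its mass cancels.

\begin{corollary}\label{cor:signs}
In the sharp case, let $f:\R\times\R^n\to\R$ have format $F$ and degree $D$, and let $0<\eps\le1/2$. Suppose that $x_1<\dots<x_q$ lie in $\Fin(|f|)$ and that
\[
(-1)^j\int_{\R^n}f(x_j,y)\,dy>\eps\int_{\R^n}|f(x_j,y)|\,dy\qquad(1\le j\le q).
\]
Then $q\le\poly_F(D,\log(1/\eps))$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:approx} to the positive and negative parts of $f$, and let $g$ be the difference of the two approximations. Then $|g-\int f\,dy|\le\eps\int|f|\,dy$, so $(-1)^jg(x_j)>0$ for all $j$. The set $\{g>0\}\subset\R$ thus has at least $\lfloor q/2\rfloor$ connected components. It has format $O_F(1)$ and degree $\poly_F(D,\log(1/\eps))$, and the bound follows from sharp o-minimality.
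\end{proof}

\end{document}
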